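\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\e}{\varepsilon}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dy}{\,\mathrm dy}
\newcommand{\Wh}{W_{\rm hom}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dive}{div}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1. }}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\title[A Lavrentiev gap in homogenization]{A Lavrentiev gap for the homogenization problem in nonlinear elasticity}
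\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The multi-cell formula with Lipschitz correctors is known to bound the homogenized energy of an incompressible material from above. We show that it is in general not the $\Gamma$-limit, and that it can be too large by any factor. The example is a three-dimensional two-phase composite with smooth inclusions. It covers neo-Hookean materials, as well as polyconvex energies for which incompressibility is preserved under weak convergence. The gap is caused by a continuous, volume preserving deformation that unties a knot without cavitation. The formula also fails for compressible materials. In dimension $d\geq11$ we deduce that quasiconvexity does not imply weak lower semicontinuity for bounded perturbations of $|F|^p+1/\det F$ with $p>d$.
\end{abstract}

\maketitle

\section{Introduction and main results}

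This paper concerns the limit as $\e\to0$ of the elastic energies
\begin{equation*}
F_\e(u)=\int_\Omega W(\tfrac x\e,\nabla u)\dx,\qquad u\in W^{1,1}(\Omega)^d,
\end{equation*}
where $\Omega\subset\R^d$ is a bounded Lipschitz domain and $W(\cdot,F)$ is periodic with cell $Y=(-\frac12,\frac12)^d$. If $W$ has standard $p$-growth, Braides \cite{Braides} and M\"uller \cite{Mueller} identified the $\Gamma$-limit as $\int_\Omega\overline W(\nabla u)\dx$ with
\begin{equation*}
\overline W(F)=\inf_{k\in\N}\ \inf_{\varphi\in W_0^{1,p}(kY)^d}\fint_{kY}W(y,F+\nabla\varphi)\dy.
\end{equation*}
Standard growth excludes the constraints on the determinant that are basic to nonlinear elasticity. For incompressible materials, $W$ is finite only on $\Sigma=\{F:\det F=1\}$. In this case Ruf and Sch\"affner \cite{RS}, building on the relaxation result of Conti and Dolzmann \cite{CD}, proved that the $\Gamma$-$\limsup$ of $F_\e$ is at most $\int_\Omega\Wh(\nabla u)\dx$, where
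\begin{equation}\label{eq:Whom}
\Wh(F)=\inf_{k\in\N}\ \inf_{\varphi\in W_0^{1,\infty}(kY)^d}\fint_{kY}W(y,F+\nabla\varphi)\dy.
\end{equation}
They left open whether this bound is the $\Gamma$-limit. They also raised two related questions: whether $\Wh=\overline W$, and whether volume preserving Sobolev maps can be approximated by piecewise affine volume preserving maps.

We answer all three questions in the negative, in dimension three and within the model classes of \cite{RS}. We work under the following hypothesis.

\begin{assumption}\label{ass}
Let $d=3$, $p\geq2$, $q\geq p/2$ and
\begin{equation}\label{eq:exponents}
\frac1p+\frac1q>1.
\end{equation}
The function $W_0:\R^{3\times3}\to[0,+\infty]$ is continuous on $\Sigma$, equals $+\infty$ outside $\Sigma$, and for some $c\geq1$
\begin{equation*}
\tfrac1c\left(|F|^p+|\cof F|^q\right)-c\leq W_0(F)\leq c\left(|F|^p+|\cof F|^q\right)\qquad\text{for all }F\in\Sigma.
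\end{equation*}
\end{assumption}

\begin{remark}
There are two main examples.
\begin{enumerate}
\item[(I)] Energies of $p$-growth with $2\leq p<3$, for which $q=p/2$. These include the neo-Hookean energy $|F|^2-3$.
\item[(II)] The polyconvex energies $|F|^p+|\cof F|^q$ with $p\geq2$ and $\frac32\leq q<\frac p{p-1}$.
\end{enumerate}
In case {\rm(II)}, deformations of finite energy cannot cavitate, and the constraint $\det\nabla u=1$ passes to weak limits of sequences with bounded energy \cite{MQY}. In case {\rm(I)} the pointwise constraint is not weakly closed \cite{KRW}. There the point of our result is that the gap persists when cavitation is forbidden.
\end{remark}

Following \cite{HM}, we call a continuous Sobolev map $u$ with locally integrable minors \emph{cavitation-free} if, in the sense of distributions,
\begin{equation}\label{eq:div}
\dive\big((\cof\nabla u)^TX(u)\big)=(\dive X)(u)\det\nabla u\qquad\text{for all }X\in C^1(\R^3)^3.
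\end{equation}
Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold. There is a smooth bounded domain $P\subset\R^3$, whose integer translates have disjoint closures, such that the two-phase composite
\begin{equation}\label{eq:composite}
W(y,F)=\begin{cases}\Lambda W_0(F)&\text{if }y\in P+\Z^3,\\ W_0(F)&\text{otherwise,}\end{cases}
\end{equation}
has the following property. For every $L>1$ there are a contrast $\Lambda\geq1$ and a non-empty, relatively open set of matrices $F\in\Sigma$ for which
\begin{equation*}
L\big(1+\overline W(F)\big)\leq\Wh(F)<+\infty.
\end{equation*}
For each such $F$ there are $u_\e\in Fx+W_0^{1,p}(\Omega)^3$ that converge uniformly to $Fx$ and satisfy
\begin{equation*}
\limsup_{\e\to0}F_\e(u_\e)\leq\frac1L\int_\Omega\Wh(F)\dx.
\end{equation*}
The maps $u_\e$ are continuous, volume preserving, cavitation-free, and injective outside a closed null set. In particular, $\int_\Omega\Wh(\nabla u)\dx$ is not the $\Gamma$-limit of $F_\e$ along any subsequence.
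\end{theorem}

The integrand \eqref{eq:composite} satisfies the hypotheses of \cite{RS}, see \cite[Remark~2]{RS}. Condition \eqref{eq:exponents} is sharp for the mechanism behind the theorem (Remark~\ref{r:sharp}), and the failure of piecewise affine approximation is Corollary~\ref{c:approx}.

Our second result concerns compressible materials with $p>d$, so that all deformations of finite energy are continuous. Set
\begin{equation*}
G(F)=|F|^p+\frac1{\det F}\quad\text{if }\det F>0,\qquad G(F)=+\infty\quad\text{otherwise.}
\end{equation*}
Quasiconvexity is understood in the sense of Morrey, that is, with test functions in $W_0^{1,\infty}$.

\begin{theorem}\label{thm:compressible}
Let $p>d$.
\begin{enumerate}
\item[(i)] If $d=3$ and $W_0=G$, then the conclusions of Theorem~\ref{thm:main} hold, with $\det\nabla u_\e>0$ a.e.\ in place of volume preservation.
\item[(ii)] If $d\geq11$, then there are $\Lambda>0$ and a quasiconvex function $W$, continuous on $\{\det F>0\}$, such that $G\leq W\leq G+\Lambda$ and $u\mapsto\int_\Omega W(\nabla u)\dx$ is not sequentially weakly lower semicontinuous on $W^{1,p}(\Omega)^d$.
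\end{enumerate}
\end{theorem}

Conti and Dolzmann \cite{CD} proved that the quasiconvex envelope gives the relaxation if it is polyconvex and $p\geq d$. Part (ii) shows that polyconvexity cannot simply be dropped from their theorem. Our integrand is not constructed to be frame indifferent, and the corresponding question for $d=3$, which underlies \cite[Problem~1]{Ball}, is not decided here. We also do not identify the $\Gamma$-limit of $F_\e$.

Several Lavrentiev gaps are known in elasticity. They come from cavitation \cite{BM}, from a corner of the domain \cite{FHM}, from self-contact of the body \cite{AKM}, or, in the recent work \cite{BHMR} on compressible neo-Hookean materials, from discontinuous dipoles. Gaps in homogenization caused by spatially varying growth go back to Zhikov \cite{Zhikov}. In Theorem~\ref{thm:main} the competitors are continuous and exactly incompressible, the boundary values are affine, and the growth is the same at every point. There is no conflict with the recently announced approximation of three-dimensional Sobolev homeomorphisms by diffeomorphisms \cite{OAI}, since our competitors are not homeomorphisms.

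\medskip

We now describe the proof. The stiff inclusions form chains, in which neighbors are hooked into each other by two parallel copies of a trefoil knot. A Lipschitz deformation of finite energy cannot separate these two curves. Hence stretching a chain stretches the inclusions, and a shear of size $\lambda$ costs $\Lambda\lambda^p$. Under \eqref{eq:exponents}, however, a deformation of finite energy can untie the trefoil. The chains then fall apart and the soft phase takes up the shear.

The untying map collapses a two-dimensional complex onto a curve. Topologically it is the classical degree-one map from a knot exterior to a solid torus. Monotone maps that are not limits of homeomorphisms go back to Bing \cite{Bing}. Closest to our work, Kangasniemi and Onninen \cite{KO} realized Bing's example as a Sobolev map with distortion in $L^r_{\rm loc}$ for all $r<\frac12$. They also derived homological restrictions on fibers from integrability of the distortion, and Lemma~\ref{L:acyclic} is in the same spirit. The difficulty here is to preserve volume. The direct volume preserving collapse just fails to be in $W^{1,2}$. We therefore wind the image curve into helices at infinitely many scales, which trades integrability of $\cof\nabla u$ for integrability of $\nabla u$. The use of generic linked curves is borrowed from Hencl and Mal\'y \cite{HeMa}. For Theorem~\ref{thm:compressible}(ii) we store the position in the periodicity cell in eight additional components of the deformation. This uses resonant plane waves, as in the examples of \v Sver\'ak \cite{Sverak} and Grabovsky \cite{Grabovsky}.

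Section~\ref{sec:prelim} contains the topological obstruction and Section~\ref{sec:untie} the untying map. The two theorems are proved in Sections~\ref{sec:main} and~\ref{sec:compressible}. In Section~\ref{sec:LB} we show that the lower bound of \cite{RS}, which requires $p\geq d$, can also differ from $\Wh$.

\section{Preliminary results and a topological obstruction}\label{sec:prelim}

We use two classical facts about a connected, oriented, smooth manifold without boundary. By the \emph{disc theorem} \cite{Palais}, two orientation preserving embeddings of a closed ball of full dimension differ by a compactly supported diffeomorphism. By \emph{Moser's theorem} \cite{Moser}, two positive volume forms whose difference has compact support and integral zero differ by a compactly supported diffeomorphism.

We call a continuous map $v:\R^d\to\R^d$ \emph{$1$-acyclic} if $H^1(v^{-1}(O);\R)=0$ for every open ball $O$.

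\begin{lemma}\label{L:acyclic}
Let $\det F>0$ and let $\varphi\in W^{1,1}(kY)^d$ be continuous up to the boundary with $\varphi=0$ on $\partial(kY)$. Extend $\varphi$ periodically or by zero, and set $v(x)=Fx+\varphi(x)$ and $J=\det\nabla v$. Then $v$ is $1$-acyclic in each of the following cases:
\begin{enumerate}
\item[(a)] $v$ is injective;
\item[(b)] $v$ is Lipschitz, $J>0$ a.e., and $1/J\in L^1_{\rm loc}$;
\item[(c)] $d=3$, $J=1$ a.e., and $\nabla v\in L^r_{\rm loc}$, $\cof\nabla v\in L^{r'}_{\rm loc}$ for some $r\in[2,\infty)$, where $\frac1r+\frac1{r'}=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\varphi$ is bounded, $v$ is proper. In case (a) it is therefore a homeomorphism of $\R^d$, and the claim follows. In the other cases fix a ball $O$ and set $O'=v^{-1}(O)$. This set does not change if we replace $\varphi$ by zero outside a sufficiently large finite union of period cells. Hence we may assume that $\varphi$ has compact support.

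\step1 Change of variables. The rows of $\cof\nabla v$ are divergence-free. This identity can be tested with compactly supported functions that are Lipschitz in case (b), or in $W^{1,r}$ in case (c). Given $g\in C_c^\infty(\R^d)$, write $g=\dive X$ with $X$ smooth, and put $\ell(x)=Fx$. Integrating over a large ball, we obtain
\begin{equation*}
\int g(v)J\dx=\int\cof\nabla v:\nabla(X\circ v)\dx=\int\cof\nabla v:\nabla(X\circ\ell)\dx=\int\cof F:\nabla(X\circ\ell)\dx=\int g\dy.
\end{equation*}
The third equality holds because $\cof\nabla v-\cof F$ is divergence-free and compactly supported. Thus $v$ pushes $J\dx$ forward to Lebesgue measure. By the area formula and $J>0$, the map $v$ is a bijection between two sets of full measure.

\step2 Periods of closed forms. Let $a$ be a smooth closed $1$-form on $O'$, identified with a vector field, and let $b\in C_c^\infty(O')^d$ be divergence-free. Define $\tilde a$ and $\tilde b$ almost everywhere on $O$ by
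\begin{equation*}
\tilde a\circ v=J^{-1}(\cof\nabla v)a,\qquad\tilde b\circ v=J^{-1}(\nabla v)b.
\end{equation*}
Then $v^*\tilde a=a$, the field $\tilde b$ has compact support in $O$, and $\int_O\tilde a\cdot\tilde b\dy=\int_{O'}a\cdot b\dx$. By Step~1 we have $\tilde a\in L^{r'}_{\rm loc}(O)^d$ and $\tilde b\in L^r(O)^d$, where in case (b) we take $r=2$ and use $1/J\in L^1_{\rm loc}$.

The field $\tilde b$ is divergence-free, since $\int\tilde b\cdot\nabla g\dy=\int b\cdot\nabla(g\circ v)\dx=0$ for smooth $g$. Next, let $\omega$ be a smooth $(d-2)$-form with compact support in $O$. Then $v^*\omega$ has compact support in $O'$, and mollification of $v$ shows that $\mathrm d(v^*\omega)=v^*\mathrm d\omega$. Therefore
\begin{equation*}
\int_O\tilde a\wedge\mathrm d\omega=\int_{O'}a\wedge\mathrm d(v^*\omega)=0.
\end{equation*}
So $\tilde a$ is closed. As $O$ is a ball, $\tilde a$ is the gradient of a function in $W^{1,r'}_{\rm loc}(O)$. It follows that $\int a\cdot b\dx=\int\tilde a\cdot\tilde b\dy=0$. Taking for $b$ a mollification of the tangent measure of a closed curve in $O'$, we see that all periods of $a$ vanish. Hence $a$ is exact.
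\end{proof}

Let $L_+,L_-\subset\R^3$ be disjoint, smoothly embedded circles. We call the pair $(L_+,L_-)$ \emph{entangled} if there is a homomorphism $\pi_1(\R^3\setminus L_-)\to\Z$ whose kernel is a free group, and $L_+$ is not null-homotopic in $\R^3\setminus L_-$. This property is invariant under diffeomorphisms of $\R^3$.

\begin{lemma}\label{L:entangled}
Let $(L_+,L_-)$ be entangled and $d\geq3$. No open set $O'\subset(\R^3\setminus L_-)\times\R^{d-3}$ with $H^1(O';\R)=0$ contains $L_+\times\{0\}$. In particular, if $v:\R^3\to\R^3$ is $1$-acyclic, then every open ball containing $v(L_+)$ meets $v(L_-)$, and
\begin{equation}\label{eq:diam}
\diam v(L_+\cup L_-)\leq2\diam v(L_+)+\diam v(L_-).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $O'$ is connected. The image of $\pi_1(O')$ in $\pi_1(\R^3\setminus L_-)$ has no non-zero homomorphism to $\R$. It therefore lies in the free kernel and is itself free. For the same reason it must then be trivial. Hence $O'$ cannot contain $L_+\times\{0\}$. The second claim follows by taking for $O'$ the preimage of the ball. For \eqref{eq:diam}, use balls centered on $v(L_+)$ with radius slightly larger than $\diam v(L_+)$.
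\end{proof}

\section{Construction of an untying deformation}\label{sec:untie}

\begin{proposition}\label{P:untie}
Let $\alpha,\beta,\gamma$ be rational numbers with
\begin{equation*}
0<\alpha\leq\beta\leq2\alpha,\qquad\gamma\geq0,\qquad\alpha+\beta+\gamma=1,
\end{equation*}
and let $0<\eta<1-\beta$ and $B=B(0,\frac14)\subset\R^3$. There exist a continuous map $u\in W^{1,1}_{\rm loc}(\R^3)^3$, a compact solid torus $V\subset B$ of revolution about the $x_3$-axis, and an entangled pair $(L_+,L_-)$ in $B$ with the following properties.
\begin{enumerate}
\item[(i)] $u$ is the identity outside $B$ and $u(B)\subset B$. It is cavitation-free, injective outside a compact null set, and smooth on an open set of full measure.
\item[(ii)] $u$ is a smooth diffeomorphism from $u^{-1}(\R^3\setminus V)$ onto $\R^3\setminus V$. The curve $u(L_\pm)$ lies in the half-plane $\{x_2=0,\ \pm x_1>0\}$, is disjoint from $V$, and surrounds the cross-section of $V$ in that half-plane.
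\item[(iii)] $\nabla u\in L^p_{\rm loc}$ if $p(\alpha+\eta)<1$, and $\cof\nabla u\in L^q_{\rm loc}$ if $q(\beta+\eta)<1$. The Jacobian $\det\nabla u$ is bounded and a.e.\ positive, and its reciprocal is locally integrable. If $\gamma=0$, then $\det\nabla u=1$ a.e.
\end{enumerate}
\end{proposition}

\begin{proof}
We identify $\R^2$ with $\C$, write $\D$ for the closed unit disc, and set $V_0=\D\times\R/2\pi\Z$.

\step1 Collapsing the trefoil exterior onto $V_0$. Let $H=\{re^{i\theta}:r^2\leq2m(\theta)\}$ be a regular hexagon of area $2\pi$ centered at the origin. The function $m$ is Lipschitz, piecewise smooth and $\frac\pi3$-periodic. It has mean $1$ and satisfies $m\geq\pi/(2\sqrt3)>\frac9{10}$. Fix a smooth function $\chi$ on $[0,1]$ with $\chi(0)=2$, $\chi=0$ on $[\frac12,1]$ and $-5\leq\chi'\leq0$. On $H\cap\{r\geq1\}$ define $t\in[0,1]$ and $\vartheta\in\R/2\pi\Z$ by
\begin{equation*}
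r^2=2-t+\chi(t)(m(\theta)-1),\qquad\vartheta=\theta-\chi'(t)\int_0^\theta(m-1).
\end{equation*}
As functions of $(t,\theta)$, these satisfy $-\partial_t(r^2)=\partial_\theta\vartheta=1-\chi'(t)(m(\theta)-1)\geq\frac12$. Hence $(t,\vartheta)$ are bi-Lipschitz coordinates and
\begin{equation}\label{eq:area}
-\mathrm dt\wedge\mathrm d\vartheta=\mathrm d(r^2)\wedge\mathrm d\theta.
\end{equation}
Moreover $\partial H=\{t=0\}$, and rotation by $\frac\pi3$ preserves $t$ and adds $\frac\pi3$ to $\vartheta$.

Gluing opposite sides of $H$ turns $H\cap\{r\geq1\}$ into a flat torus $S$ with one hole. Consider the compact flat manifold
\begin{equation*}
E=(S\times\R)\big/\big((\xi,s+2\pi)\sim(e^{i\pi/3}\xi,s)\big).
\end{equation*}
This is the classical description of the exterior of the trefoil knot as a bundle over the circle with monodromy of order six, see \cite[Chapter~10]{Rolfsen}. The kernel of $\pi_1(E)\to\pi_1(\R/2\pi\Z)$ is the free group $\pi_1(S)$. The curve $\partial S$ represents the commutator of its two generators, so it is not null-homotopic in $E$. It is a longitude of the knot.

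Choose $R:[0,1]\to[0,1]$ such that $R^2$ is smooth with positive derivative on $(0,1]$, equals $t^{1+\gamma}$ near $0$, and equals $t$ near $1$. If $\gamma=0$, take $R^2=t$. For $n\in\Z$ define
\begin{equation*}
\Phi:E\to V_0,\qquad\Phi(\xi,s)=\Big(R(t)\,e^{-i(\vartheta+(n+\frac16)s)},\,s\Big).
\end{equation*}
This respects the identification defining $E$, and it is continuous because $R(0)=0$. It maps $\{t=0\}$ onto the axis of $V_0$. It maps $\{t>0\}$ bijectively and locally bi-Lipschitz onto the complement of the axis, with Jacobian $(R^2)'(t)$ by \eqref{eq:area}. Near $\partial E$ it is a smooth volume preserving diffeomorphism.

A meridian of the trefoil meets $\partial S$ once. Its image under $\Phi$ therefore winds once in the $s$-direction, and changing $n$ changes its winding number around the axis by any prescribed integer. We fix $n$ such that this image is isotopic in $\partial V_0$ to $\{1\}\times\R/2\pi\Z$.

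\step2 Winding up the axis. Let $T$ be a large integer such that the first two of the numbers
\begin{equation*}
\kappa=T^{\beta-\alpha},\qquad N=T^{1-2\alpha+\beta},\qquad M=T^{(1+\gamma)/2},\qquad\rho=T^{\alpha-1}
\end{equation*}
are integers. Our assumptions on the exponents give
\begin{equation}\label{eq:scales}
\rho=\frac\kappa N=\frac{\kappa^{-1/2}}M,\qquad\kappa\geq1,\qquad N\leq T,\qquad\kappa\rho=T^{\beta-1}.
\end{equation}
We take $T$ so large that $\rho\leq\frac1{16}$ and $\kappa\rho\leq1$. In polar coordinates $(r,\theta)$ on the target, the formulas
\begin{equation*}
\tfrac12r^2=\tfrac18+\kappa^{-1/2}x_1,\qquad\theta=\kappa^{1/2}x_2
\end{equation*}
define an area preserving embedding of a neighborhood of the disc $\{x'=(x_1,x_2):|x'|\leq1/M\}$ into the interior of $\D$. By the disc theorem, and Moser's theorem on the remaining annulus, it agrees on this disc with an area preserving diffeomorphism $\Pi$ of $\R^2$ supported in the interior of $\D$. Let $f$ be smooth, supported in the interior of $\D$, and equal to $-\kappa^{-1/2}x_2$ for $|x'|\leq1/M$. Put
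\begin{equation*}
\sigma(x',s)=(\Pi(x'),s+f(x')),\qquad\tau(x',s)=(e^{i\kappa s}x',s),\qquad g=\tau\circ\sigma\circ\tau^{-1}.
\end{equation*}
Then $g$ is a volume preserving diffeomorphism of $\R^3$. It commutes with translation by $2\pi e_3$ and is the identity on a neighborhood of $\{|x'|\geq1\}$.

Let $D={\rm diag}(M,M,N)$ and $h=g\circ D^{-1}$. For $y\in\D\times\R$ write $\zeta_1+i\zeta_2=e^{-i\rho y_3}y'$. By \eqref{eq:scales}, the cylindrical coordinates $(r,\theta,s)$ of $h(y)$ are given by
\begin{equation*}
\tfrac12r^2=\tfrac18+\rho\zeta_1,\qquad\theta=\rho y_3,\qquad s=\rho\,(y_3/\kappa-\zeta_2).
\end{equation*}
Here $\frac18\leq r^2\leq\frac38$. Hence $h$ maps $\D\times\R$ into itself, and on this cylinder
\begin{equation}\label{eq:h}
\|\nabla h\|\leq C_0\rho,\qquad\|(\nabla h)^{-1}\|\leq C_0/\rho
\end{equation}
in the operator norm, with a constant $C_0$ that does not depend on $T$. We now fix $T$ such that in addition $C_0\leq T^\eta$. Then $C_0\rho<1$. From here on, the constants implicit in $\lesssim$ and $\approx$ may depend on $T$.

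For $k\geq0$ set $g_k=D^{-k}\circ g\circ D^k$ and
\begin{equation*}
\psi_k=g_0\circ g_1\circ\dots\circ g_k=h^k\circ g\circ D^k.
\end{equation*}
Since $N$ is an integer, these maps descend to volume preserving diffeomorphisms of $V_0$. For $k\geq1$ we have $\psi_k=\psi_{k-1}$ on $\{|x'|\geq M^{-k}\}$. On the complement we use $\psi_{k-1}=h^k\circ D^k$ and \eqref{eq:h} to get $|\psi_k-\psi_{k-1}|\leq(C_0\rho)^k\sup|g-{\rm id}|$. Thus $\psi_k$ converges uniformly to a continuous map $\psi:V_0\to V_0$, which equals $\psi_k$ on $\{|x'|\geq M^{-k-1}\}$. Off the axis, $\psi$ is smooth, injective and volume preserving. Near $\partial V_0$ it is the identity.

\step3 Estimates for $w=\psi\circ\Phi$. We have $R\approx t^{(1+\gamma)/2}$, $R'\approx R/t$ and $\det\nabla w=(R^2)'\approx t^\gamma$. Consider the region where $M^{-k-1}<R(t)\leq M^{-k}$, so that $t\approx T^{-k}$, and put $\Phi_k=D^k\circ\Phi$ in local coordinates. Then
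\begin{equation*}
|\nabla\Phi_k|\lesssim M^kR/t+N^k\lesssim T^k.
\end{equation*}
The local inverse of $\Phi_k$ is given by
\begin{equation*}
t=R^{-1}(M^{-k}|y'|),\qquad\vartheta=-\arg y'-(n+\tfrac16)N^{-k}y_3,\qquad s=N^{-k}y_3,
\end{equation*}
where $|y'|\approx1$. Consequently $|(\nabla\Phi_k)^{-1}|\lesssim1$ and $|(\nabla\Phi_k)^{-T}\nabla t|\lesssim t$.

In this region $w=h^k\circ g\circ\Phi_k$. Using \eqref{eq:h}, $C_0^k\lesssim t^{-\eta}$ and $\cof\nabla w=\det\nabla w\,(\nabla w)^{-T}$, we find
\begin{equation}\label{eq:west}
\begin{gathered}
|\nabla w|\lesssim(C_0\rho T)^k\lesssim t^{-\alpha-\eta},\qquad|\cof\nabla w|\lesssim t^\gamma(C_0/\rho)^k\lesssim t^{-\beta-\eta},\\
|(\cof\nabla w)\nabla t|\lesssim t^{1-\beta-\eta}.
\end{gathered}
\end{equation}
By \eqref{eq:area}, the volume of $\{t<\delta\}$ is proportional to $\delta$. Together with $\gamma<1$, this gives the integrability claimed in (iii). The map $w$ is continuous and locally Lipschitz off the set $\{t=0\}$, which in flat local coordinates lies in finitely many planes. Hence $w$ is absolutely continuous on almost every line, and so it is a Sobolev map.

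The identity \eqref{eq:div} holds for $w$ on $\{t>0\}$. To extend it across $\{t=0\}$, multiply the test function by a cut-off function of $t/\delta$. The error is at most $C\delta^{-1}\int_{\{t<\delta\}}|(\cof\nabla w)\nabla t|$, which tends to zero by \eqref{eq:west}.

\step4 Transfer to $\R^3$. For $|x'|<3$ set
\begin{equation*}
\Xi(x',s)=\big(\sqrt{6+2x_1}\,\cos s,\ \sqrt{6+2x_1}\,\sin s,\ -x_2\big).
\end{equation*}
This is a volume and orientation preserving embedding, and $V=\Xi(V_0)$ is a solid torus of revolution. Remove the interior of $V$ from $S^3=\R^3\cup\{\infty\}$ and glue in $E$, identifying collars of the boundaries by $\Xi\circ\Phi$. We obtain a closed oriented smooth manifold $\mathcal M$.

The set $V'=S^3\setminus{\rm int}\,V$ is a solid torus in which $\Xi(\{1\}\times\R/2\pi\Z)$ bounds a disc. By the choice of $n$, the manifold $\mathcal M$ is thus the trefoil exterior filled in along a meridian. Hence it is diffeomorphic to $S^3$. By the disc theorem there is an orientation preserving diffeomorphism $\Theta:S^3\to\mathcal M$ that is the identity near $\infty$. The volume forms of $\R^3$ and $E$ combine to a smooth volume form on $\mathcal M\setminus\{\infty\}$, and $E$ and $V$ both have volume $2\pi^2$. By Moser's theorem we may therefore assume that $\Theta$ preserves volume. Define
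\begin{equation*}
u=\Xi\circ w\circ\Theta\quad\text{on }\Theta^{-1}(E),\qquad u=\Theta\quad\text{elsewhere},
\end{equation*}
and
\begin{equation*}
L_+=\Theta^{-1}\big(\Xi(\{|x'|=2\}\times\{0\})\big),\qquad L_-=\Theta^{-1}\big(\Xi(\{|x'|=2\}\times\{\pi\})\big).
\end{equation*}
After rescaling domain and target by the same factor, (i)--(iii) hold.

It remains to check that the pair is entangled. The curve $\Theta(L_-)$ is a core circle of $V'$, so $\mathcal M\setminus\Theta(L_-)$ deformation retracts onto $E$. Thus $\pi_1(\R^3\setminus L_-)\cong\pi_1(E)$. The annulus $\Xi(\{1\leq|x'|\leq2\}\times\{0\})$ is a homotopy from $\Theta(L_+)$ to $\partial S\times\{0\}$ that avoids $\Theta(L_-)$. The claim now follows from the description of $\pi_1(E)$ in Step~1.
\end{proof}

We fix disjoint closed tubular neighborhoods $\mathcal T_\pm=\iota_\pm(\D\times S^1)$ of $L_\pm=\iota_\pm(\{0\}\times S^1)$, so thin that $\pm u_1>0$ on $\mathcal T_\pm$. For $|a|<1$ let $L_\pm^a=\iota_\pm(\{a\}\times S^1)$. Each pair $(L_+^a,L_-^a)$ is the image of $(L_+,L_-)$ under a diffeomorphism of $\R^3$ and hence is entangled.

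Under Assumption~\ref{ass} we have $\frac13<\frac1p\leq\frac12$ and $1-\frac1q<\frac1p$. We then apply Proposition~\ref{P:untie} with
\begin{equation}\label{eq:choice}
\max\{\tfrac13,1-\tfrac1q\}<\alpha<\tfrac1p,\qquad\beta=1-\alpha,\qquad\gamma=0
\end{equation}
and with $\eta$ small. This gives $\det\nabla u=1$, $\nabla u\in L^p_{\rm loc}$ and $\cof\nabla u\in L^q_{\rm loc}$.

\begin{corollary}\label{c:approx}
For no $r>1$ is this map $u$ a weak limit in $W^{1,r}_{\rm loc}(\R^3)^3$ of homeomorphisms of $\R^3$. Nor is it such a limit of Lipschitz, in particular piecewise affine, maps with Jacobian $1$ that equal the identity outside a bounded set.
\end{corollary}

\begin{proof}
The members $v_j$ of such a sequence are $1$-acyclic, by definition or by Lemma~\ref{L:acyclic}. By Rellich's theorem, Fubini's theorem and Fatou's lemma, there are $a$ and a subsequence that converges to $u$ weakly in $W^{1,r}(L_+^a\cup L_-^a)^3$, and hence uniformly on these curves. Some open ball in $\{y_1>0\}$ contains $u(L_+^a)$. For large $j$ it contains $v_j(L_+^a)$ and misses $v_j(L_-^a)$, contrary to Lemma~\ref{L:entangled}.
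\end{proof}

\section{Construction of the composite -- proof of Theorem~\ref{thm:main}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $u$ be the map obtained from \eqref{eq:choice}. Constants $C$ are independent of $\Lambda$, $\lambda$, $k$ and $F$. Constants $C_\lambda$ may in addition depend on the shear parameter $\lambda$ introduced in Step~3.

\step1 The inclusion. Define the periodic version of $u$ by
\begin{equation}\label{eq:U}
U(x)=z+u(x-z)\qquad\text{for }x\in z+\overline Y,\ z\in\Z^3.
\end{equation}
The curves $u(L_+)$ and $u(L_-)+e_1$ can be joined by an arc in the open set
\begin{equation*}
\big((0,1)\times(-\tfrac14,\tfrac14)^2\big)\setminus(V+\Z^3).
\end{equation*}
Let $P'$ be a smooth connected neighborhood of the two curves and the arc, compactly contained in this set. Then $P'\subset\{\delta<x_1<1-\delta\}$ for some $\delta>0$. Put $P=U^{-1}(P')$ and $\mathcal P=P+\Z^3$.

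By Proposition~\ref{P:untie}(ii), $P$ is a smooth bounded domain, its integer translates have disjoint closures, and $U$ is a diffeomorphism near $\overline P$. In particular, $\nabla U$ and its inverse are bounded on $\mathcal P$. After shrinking the tubes, we have $\mathcal T_+\subset P$ and $\mathcal T_-\subset P-e_1$.

\step2 We claim that
\begin{equation}\label{eq:lower}
\Wh(F)\geq\Lambda\big(C^{-1}|Fe_1|^p-C\big)\qquad\text{for all }F\in\Sigma.
\end{equation}
Let $\varphi$ be a competitor in \eqref{eq:Whom} with finite energy, extended periodically, and set $v=Fx+\varphi$. By Lemma~\ref{L:acyclic}(b), $v$ is $1$-acyclic. For almost every $a$ and all $s\in S^1$, estimate \eqref{eq:diam} gives
\begin{equation*}
|v(\iota_+(a,s))-v(\iota_-(a,s))|\leq2\int_{L_+^a\cup L_-^a}|\nabla v|\,\mathrm d\mathcal H^1.
\end{equation*}
We integrate in $(a,s)$ and use Poincar\'e's inequality on $P$ and on $P-e_1$. The same argument applies to every integer translate, so
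\begin{equation*}
\Big|\fint_{P+z}v\dx-\fint_{P+z-e_1}v\dx\Big|\leq C\int_{(P+z)\cup(P+z-e_1)}|\nabla v|\dx\qquad\text{for all }z\in\Z^3.
\end{equation*}
Now sum over $z\in\{1,\dots,k\}^3$. The differences telescope and $v(x+ke_1)=v(x)+kFe_1$. By periodicity of $\nabla v$ we obtain
\begin{equation*}
k^3|Fe_1|\leq C\int_{kY\cap\mathcal P}|\nabla v|\dx.
\end{equation*}
H\"older's inequality yields $|Fe_1|^p\leq Ck^{-3}\int_{kY\cap\mathcal P}|\nabla v|^p\dx$. The lower bound on $W_0$, together with $W_0\geq0$, gives \eqref{eq:lower}.

\step3 A competitor that unhooks the chains. Let $F_\lambda=I+\lambda e_2\otimes e_1$ with $\lambda>0$, and let $F=QF_\lambda$ with $Q\in\Sigma$ and $|Q|<2$. These matrices form a relatively open neighborhood of $F_\lambda$ in $\Sigma$, and they satisfy $|Fe_1|\geq\lambda/4$.

Choose a smooth $1$-periodic function $\zeta$ with $\zeta''=-1$ on $[\delta,1-\delta]$. For odd $k\geq3$, let $\chi_k\in C_c^\infty(kY)$ equal $1$ on $(k-1)Y$, with $C^2$-norm bounded independently of $k$. Let $\Psi_k$ be the time-one flow of the vector field $-\lambda\,{\rm curl}(\chi_k\zeta(x_1)e_3)$. Then $\Psi_k$ is a volume preserving diffeomorphism supported in $kY$, with $|\nabla\Psi_k|\leq C_\lambda$. At points of $kY$ whose distance from the boundary exceeds $C_\lambda$, we have $\Psi_k(x)=x+\lambda\zeta'(x_1)e_2$, and therefore
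\begin{equation*}
F\nabla\Psi_k=Q\big(I+\lambda(1+\zeta''(x_1))\,e_2\otimes e_1\big).
\end{equation*}
This matrix equals $Q$ on $P'+\Z^3$.

Set $v_k=F\,\Psi_k\circ U$. Since $k$ is odd, $kY$ is a union of unit cells up to a null set, and $v_k=Fx$ near its boundary. The map $v_k$ inherits from $u$ that it is continuous, volume preserving, cavitation-free and injective outside a closed null set. Almost everywhere we have
\begin{equation*}
W_0(\nabla v_k)\leq C_\lambda\big(|\nabla U|^p+|\cof\nabla U|^q\big),
\end{equation*}
and the right-hand side is periodic and integrable over $Y$. On $\mathcal P\cap kY$, outside a boundary layer of width $C_\lambda$, we have $\nabla v_k=Q\nabla U$ and hence $W_0(\nabla v_k)\leq C$. Consequently, for $k\geq\Lambda$,
\begin{equation}\label{eq:upper}
\overline W(F)\leq\fint_{kY}W(y,\nabla v_k)\dy\leq C\Lambda+C_\lambda\Big(1+\frac\Lambda k\Big)\leq C\Lambda+2C_\lambda.
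\end{equation}

\step4 Conclusion. Let $C$ be the larger of the constants in \eqref{eq:lower} and \eqref{eq:upper}. First choose $\lambda$ with $C^{-1}(\lambda/4)^p-C\geq L(C+1)$. Then choose $\Lambda\geq2C_\lambda+1$, and finally an odd $k\geq\max\{\Lambda,3\}$. For all $F$ as in Step~3 we obtain
\begin{equation*}
L\Big(1+\fint_{kY}W(y,\nabla v_k)\dy\Big)\leq L(C+1)\Lambda\leq\Wh(F)\leq\Lambda W_0(F)<+\infty.
\end{equation*}
Extend $\varphi=v_k-Fx$ periodically from $kY$. Set $u_\e(x)=Fx+\e\varphi(x/\e)$ on those cubes $\e k(z+Y)$, $z\in\Z^3$, that are contained in $\Omega$, and $u_\e(x)=Fx$ elsewhere. Then $u_\e\to Fx$ uniformly and $F_\e(u_\e)\to|\Omega|\fint_{kY}W(y,\nabla v_k)\dy$. This proves the theorem.
\end{proof}

\begin{remark}[The role of the exponents]\label{r:sharp}
Step~2 uses only that $v$ is a $1$-acyclic Sobolev map. By Lemma~\ref{L:acyclic}, the bound \eqref{eq:lower} therefore survives if \eqref{eq:Whom} is enlarged to include all Sobolev homeomorphisms. It also survives if we include all continuous deformations with $\nabla v\in L^r$ and $\cof\nabla v\in L^{r'}$ for some $r\geq2$. Thus, for $p\geq2$ and $q\geq p/2$, continuous deformations of finite energy can unhook the chains exactly when \eqref{eq:exponents} holds. The Mooney--Rivlin energy, with $p=q=2$, is a borderline case in which they cannot. We make no claim on whether $\Wh$ is the $\Gamma$-limit when $\frac1p+\frac1q\leq1$.
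\end{remark}

\section{Compressible materials -- proof of Theorem~\ref{thm:compressible}}\label{sec:compressible}

In this section we apply Proposition~\ref{P:untie} with $\alpha=\beta<\frac1p$, $\gamma=1-2\alpha$ and $\eta$ small. We define $U$ by \eqref{eq:U}, so that $G(\nabla U)\in L^1(Y)$.

\begin{proof}[Proof of Theorem~\ref{thm:compressible}(i)]
We repeat the proof of Theorem~\ref{thm:main}. Lipschitz competitors with finite energy satisfy the hypotheses of Lemma~\ref{L:acyclic}(b), so Step~2 is unchanged. In Step~3 we have $\det\nabla v_k=\det\nabla U$, and hence $G(\nabla v_k)\leq C_\lambda G(\nabla U)$. The remaining arguments are the same.
\end{proof}

For part (ii) we use the following result of \cite[Section~3]{CD}. Let $W$ be continuous on $\{\det F>0\}$ with $G\leq W\leq c(G+1)$. Then
\begin{equation*}
W^{\rm qc}(F)=\inf_{\varphi\in W_0^{1,\infty}(Y)^d}\int_YW(F+\nabla\varphi)\dx
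\end{equation*}
is quasiconvex, and it is continuous on $\{\det F>0\}$.

\begin{proof}[Proof of Theorem~\ref{thm:compressible}(ii)]
\step1 The integrand. Write $x=(x',x'',x''')\in\R^3\times\C^4\times\R^{d-11}$. Let $n_j=e_j$ for $j=1,2,3$ and $n_4=-(e_1+e_2+e_3)$, and define
\begin{equation*}
\widehat U(x)=\Big(U(x'),\ x''+\tfrac1{2\pi i}\big(e^{2\pi in_j\cdot x'}\big)_{j=1}^4,\ x'''\Big).
\end{equation*}
The gradient $\nabla\widehat U=A(x')$ is $\Z^3$-periodic. It is block triangular, so $\det A=\det\nabla U$ and $G(A)$ is locally integrable. Moreover, $A$ is continuous on an open set $\mathcal O\subset\R^3/\Z^3$ of full measure.

Let $K$ be the closure of $A(\mathcal O)$. For $F\in K$, the four complex rows of $F-I$ that belong to the factor $\C^4$ have the form $\chi_j(F)n_j$, where $\chi_j(F)=e^{2\pi in_j\cdot\xi(F)}$ for a unique $\xi(F)\in\R^3/\Z^3$. In particular,
\begin{equation}\label{eq:K}
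|\chi_j|=1,\qquad\chi_1\chi_2\chi_3\chi_4=1,\qquad\text{and}\qquad F=A(\xi(F))\ \text{ whenever }\xi(F)\in\mathcal O.
\end{equation}
Set $f=\min\{1,\dist(\cdot,K)\}$ and $W_\Lambda=(G+\Lambda f)^{\rm qc}$. This function is quasiconvex. Since $G$ is polyconvex, $G\leq W_\Lambda\leq G+\Lambda f$. The maps $\e\widehat U(\cdot/\e)$ converge weakly in $W^{1,p}(\Omega)^d$ to the identity, and their $W_\Lambda$-energies converge to $|\Omega|\int_{\R^3/\Z^3}G(A)$, which does not depend on $\Lambda$. It therefore suffices to prove that $\sup_\Lambda W_\Lambda(I)=+\infty$.

Suppose not. Then there are $\varphi_k\in W_0^{1,\infty}(Y)^d$, which we extend periodically, with
\begin{equation*}
\sup_k\int_YG(I+\nabla\varphi_k)\dx<+\infty,\qquad\int_Yf(I+\nabla\varphi_k)\dx\to0.
\end{equation*}

\step2 Choice of a scale. Let $a_k$ be the $x_1$-derivative of the first complex component of $\varphi_k$. It has mean zero on $Y$, and $|a_k|\to1$ in measure. By the weak $L^1$ estimate for the maximal function, for large $k$ we find Lebesgue points $x_k\in Y$ of $a_k$ with $|a_k(x_k)|>\frac34$ at which the maximal function of $G(I+\nabla\varphi_k)$ stays bounded and that of $f(I+\nabla\varphi_k)$ tends to zero.

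Follow the dyadic subcubes of $Y$ that contain $x_k$. We find such a cube $Q_k$ and a child $Q_k'$ with $|\fint_{Q_k}a_k|\leq\frac12<|\fint_{Q_k'}a_k|$. Let $c_k$ and $r_k$ be the center and the side length of $Q_k$, and put
\begin{equation*}
v_k(x)=x+r_k^{-1}\big(\varphi_k(c_k+r_kx)-\varphi_k(c_k)\big).
\end{equation*}
These maps are $1$-acyclic by Lemma~\ref{L:acyclic}(b). They are bounded in $W^{1,p}_{\rm loc}(\R^d)^d$, and $f(\nabla v_k)\to0$ in $L^1_{\rm loc}$. Along a subsequence, $v_k\to v$ weakly in $W^{1,p}_{\rm loc}$ and, since $p>d$, locally uniformly. We may also assume that $Q_k'$ corresponds to a fixed child $Y'$ of $Y$.

\step3 Identification of $v$. Choose measurable $F_k(x)\in K$ nearest to $\nabla v_k(x)$. The difference $\nabla v_k-F_k$ is bounded in $L^p_{\rm loc}$ and tends to zero locally in measure. Hence it tends to zero in $L^3_{\rm loc}$. We may assume that $\chi_j(F_k)$ converges weakly$^*$ in $L^\infty$ to some $m_j$. The $j$-th complex component of $v-{\rm id}$ then has gradient $m_jn_j$, so $m_j$ depends only on $n_j\cdot x'$. By Step~2,
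\begin{equation}\label{eq:stop}
\Big|\fint_Ym_1\dx\Big|\leq\frac12\leq\Big|\fint_{Y'}m_1\dx\Big|.
\end{equation}

Any three of the vectors $n_j$ are linearly independent. The weak continuity of $3\times3$ minors thus shows that the product of any three of the functions $\chi_j(F_k)$ converges weakly to the product of their limits. By \eqref{eq:K} we obtain
\begin{equation}\label{eq:product}
\overline{m_l}=\prod_{j\neq l}m_j\qquad\text{for }l=1,\dots,4.
\end{equation}
Hence $|m_l|^2=m_1m_2m_3m_4$ does not depend on $l$. Since $m_1$ and $m_2$ depend on different variables, the common modulus is a constant $\mu$, and $\mu=\mu^3$. By \eqref{eq:stop}, $\mu=1$. So $\chi_j(F_k)\to m_j$ strongly in $L^2_{\rm loc}$, and almost everywhere along a subsequence.

By \eqref{eq:product}, the product $m_1(x_1)m_2(x_2)m_3(x_3)$ is a function of $x_1+x_2+x_3$. Apply $\partial_1-\partial_2$ and $\partial_1-\partial_3$ in the sense of distributions and separate variables. This gives $m_j'=2\pi i\tau m_j$ for $j=1,2,3$, with a common constant $\tau$. It is real because $|m_j|=1$, and non-zero by \eqref{eq:stop}. Thus $\xi(F_k(x))\to\tau x'+b$ almost everywhere for some $b\in\R^3$. By \eqref{eq:K} and the continuity of $A$ on $\mathcal O$, we conclude that $\nabla v(x)=A(\tau x'+b)$. Translating and dilating in domain and target, which preserves $1$-acyclicity, we may assume that $v=\widehat U$.

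\step4 The contradiction. The compact set $\widehat U(L_+\times\{0\})$ lies in $\{y_1>0\}$. Choose open balls with
\begin{equation*}
\widehat U(L_+\times\{0\})\subset O\Subset O_1\subset\{y_1>0\}.
\end{equation*}
The open set $D=\widehat U^{-1}(O_1)$ is bounded and disjoint from $L_-\times\R^{d-3}$. For large $k$ we have $v_k(\partial D)\cap O=\emptyset$ and $v_k(L_+\times\{0\})\subset O$. Then $O'=D\cap v_k^{-1}(O)$ is a union of components of $v_k^{-1}(O)$, so $H^1(O';\R)=0$. As $O'$ contains $L_+\times\{0\}$, this contradicts Lemma~\ref{L:entangled}.
\end{proof}

\section{Remarks on the lower bound}\label{sec:LB}

For incompressible integrands with $W(y,F)\geq\frac1c|F|^p-c$ and $p\geq d$, a lower bound for the $\Gamma$-limit is given in \cite[Section~4]{RS}. Its density is $\underline W=\sup_n\overline{W_n}$, where the $W_n\leq W$ are truncations with standard $p$-growth, and it is asked there whether $\underline W=\Wh$.

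Assumption~\ref{ass} forces $p<3$, so Theorem~\ref{thm:main} does not apply to this question. However, apart from coercivity, the hypotheses of \cite{RS} on a periodic Carath\'eodory integrand are only that $\Wh$ is finite on $\Sigma$ and that
\begin{equation}\label{eq:RS}
W(y,F_1F_2)\leq c(1+W(y,F_1))(1+W(y,F_2)),\qquad W(y,F)\leq c(1+\Wh(F))
\end{equation}
on $\Sigma$. These allow the growth to vary in space. A negative answer then follows by a much simpler route, namely by using the scalar fractal example of Balci, Diening and Surnachev \cite{BDS} as a shear.

\begin{proposition}
Let $d=3\leq p<r$. There is a periodic set $\mathcal S$ such that $W(y,F)=|F|^p+\mathbf 1_{\mathcal S}(y)|F|^r$, $F\in\Sigma$, satisfies the hypotheses of \cite{RS}, and $\underline W(F)<\Wh(F)$ for some $F\in\Sigma$.
\end{proposition}

\begin{proof}
Fix $\frac{p-2}{p-1}<\nu<\frac{r-2}{r-1}$. Let $\mathcal C\subset[-\frac18,\frac18]$ be the symmetric self-similar Cantor set of dimension $\nu$, and let $\mu$ be its natural probability measure. Set $\mathcal S\cap Y=\{y\in Y:|y_3|<2\dist(y_2,\mathcal C)\}$.

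\step1 We show that $\Wh(F)\geq|F|^r/C$. Let $v=Fx+\varphi$ with $\varphi$ Lipschitz and $kY$-periodic. Since $\mathcal S\cap Y$ contains $\{|y_2|>\frac38\}\cap Y$, Jensen's inequality on lines gives
\begin{equation}\label{eq:columns}
|Fe_j|^r\leq C\fint_{kY}\mathbf 1_{\mathcal S}|\nabla v|^r\dy
\end{equation}
for $j=1,3$.

For $j=2$, fix $y_1$ and an integer $y_3$. Let $I_i$ be the complementary intervals of $\mathcal C+\Z$ in one period of length $k$, and let $\Delta_i$ be the square in the $(y_2,y_3)$-plane with diagonal $I_i\times\{y_3\}$. Up to null sets, these squares are disjoint and lie in the section of $\mathcal S$. As $v$ is Lipschitz and $\mathcal C$ is a null set, the inequalities of Morrey and H\"older yield, for almost every $y_1$,
\begin{equation*}
k|Fe_2|\leq C\sum_i|I_i|^{1-\frac2r}\|\nabla v\|_{L^r(\Delta_i)}\leq Ck^{1-\frac1r}\Big(\sum_i\int_{\Delta_i}|\nabla v|^r\Big)^{\frac1r}.
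\end{equation*}
Here we used $\sum_i|I_i|^{(r-2)/(r-1)}\leq Ck$, which holds by the choice of $\nu$. Taking $r$-th powers, integrating in $y_1$ and summing over $y_3$ gives \eqref{eq:columns} for $j=2$.

The second inequality in \eqref{eq:RS} follows. The first one and the finiteness of $\Wh$ on $\Sigma$ are immediate.

\step2 Let $\omega$ be smooth with $\omega=0$ on $(-\infty,-1]$ and $\omega=1$ on $[1,\infty)$, and put
\begin{equation*}
g(y)=\int\omega\Big(\frac{2(y_2-s)}{|y_3|}\Big)\,\mathrm d\mu(s),\qquad y\in Y.
\end{equation*}
Then $g$ extends continuously across $\{y_3=0\}$, the function $g-y_2$ has periodic boundary values, and $\nabla g=0$ on $\mathcal S$. Elsewhere $|\nabla g|\leq C|y_3|^{\nu-1}$, and the sections of $Y\setminus\mathcal S$ in the $y_2$-direction have length at most $C|y_3|^{1-\nu}$. Since $(1-\nu)(p-1)<1$, we obtain $g\in W^{1,p}(Y)$.

For $F=I+\lambda e_1\otimes e_2$ and $\varphi=\lambda(g-y_2)e_1$, the matrix $F+\nabla\varphi=I+\lambda e_1\otimes\nabla g$ belongs to $\Sigma$ and equals $I$ on $\mathcal S$. Under standard growth, periodic correctors are admissible in the multi-cell formula \cite{Mueller}. Applying this to each $W_n\leq W$, we get $\underline W(F)\leq C(1+|\lambda|^p)$. For large $\lambda$ this is smaller than the bound in Step~1.
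\end{proof}

\end{document}
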